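\documentclass[10pt]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb,mathrsfs}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\bP}{\mathbb P}
\newcommand{\bT}{\mathbb T}\newcommand{\bB}{\mathbb B}\newcommand{\bH}{\mathbb H}
\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}
\newcommand{\co}{\mathcal O}\newcommand{\cQ}{\mathcal Q}\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}\newcommand{\cU}{\mathcal U}\newcommand{\cW}{\mathcal W}
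\newcommand{\cZ}{\mathcal Z}\newcommand{\sC}{\mathscr C}
\newcommand{\fg}{\mathfrak g}\newcommand{\fm}{\mathfrak m}\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}\newcommand{\fq}{\mathfrak q}\newcommand{\fX}{\mathfrak X}
\newcommand{\sF}{\mathsf F}\newcommand{\sH}{\mathsf H}\newcommand{\sK}{\mathsf K}
\newcommand{\hot}{\widehat{\otimes}}\newcommand{\hco}{\widehat{\co}}
\newcommand{\hS}{\widehat S}\newcommand{\hU}{\widehat U}
\newcommand{\an}{\mathrm{an}}\newcommand{\dR}{\mathrm{dR}}\newcommand{\Std}{\mathrm{Std}}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Ker}{Ker}\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sen}{Sen}

\begin{document}
\title{Partially de Rham representations, wall-crossing, and partial classicality for $\GL_n$}
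\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $L$ be a finite extension of $\Q_p$ and $J$ a proper subset of its embeddings. We prove that a $p$-adic eigenform on a definite unitary group of any rank is $J$-classical if and only if its Galois representation is $J$-de Rham with regular weights, provided its Sen weights are distinct at one embedding outside $J$. No finite slope hypothesis is made. As an application, such eigenforms are exactly those in the Zariski closure of the classical points with the same weights at $J$. The proof combines wall-crossing functors with the Lubin--Tate tower to produce an action of an affine Hecke algebra.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}
Let $F$ be a totally real field, $\wp$ a place of $F$ above $p$, and $L:=F_\wp$. Let $\Sigma$ be the set of embeddings of $L$ in a large finite extension $E$ of $\Q_p$. Let $\mathbf G$ be a definite unitary similitude group in $n\geq2$ variables, with a factor $G=\GL_n(L)$ at $\wp$. We fix a level $K^\wp$ away from this factor, and a residual Galois representation $\overline\rho$ which is absolutely irreducible, not induced, and generic (see \S\ref{sec:setup}). The space
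\[
\Pi:=\cC\big(\mathbf G(\Q)\backslash\mathbf G(\mathbb A^\infty)/K^\wp,E\big)_{\overline\rho}
\]
is an admissible unitary Banach representation of $G$, with an action of a big Hecke algebra $\bT$. A point $z$ of the rigid space $\fX:=(\mathrm{Spf}\,\bT)^{\mathrm{rig}}$ gives a Galois representation $\rho_z$, with restriction $\rho_{z,\wp}$ to $\Gal_L$, and an eigenspace $\widehat\Pi(\rho_z)\subseteq\Pi$. A basic problem of the $p$-adic Langlands program is to read the $p$-adic Hodge theory of $\rho_{z,\wp}$ in $\widehat\Pi(\rho_z)$.

Write $\Lie G\otimes_{\Q_p}E=\prod_{\sigma\in\Sigma}\fg_\sigma$. Let $J\subseteq\Sigma$, and let $\lambda=(\lambda_{\sigma,1}>\dots>\lambda_{\sigma,n})_{\sigma\in J}$ be integers. Denote by $\sF_\lambda$ the irreducible representation of $\fg_J:=\prod_{\sigma\in J}\fg_\sigma$ of highest weight $(\lambda_{\sigma,i}+i-1)$. We call $z$ \emph{$J$-classical of weight $\lambda$} if $\Hom_{\fg_J}\big(\sF_\lambda,\widehat\Pi(\rho_z)^{\an}\big)\neq0$, and \emph{classical} if this holds for $J=\Sigma$ and some $\lambda$.

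In his work on $\cL$-invariants \cite{D1}, Ding used the fact that $J$-classical points of eigenvarieties for $\GL_2$ are \emph{$J$-de Rham}, that is, $D_{\dR}(\rho_{z,\wp})_\sigma$ has full dimension for $\sigma\in J$. He conjectured a converse \cite[Conj.~A.9]{D1}: on the Hilbert eigenvariety, the $J$-de Rham points of given weights at $J$ should form the Zariski closure of the classical points with these weights. This is a version of the Fontaine--Mazur conjecture for one embedding at a time.

For $n=2$, the implication from de Rham to classical goes back to Kisin \cite{Ki} and Emerton \cite{Em}. Pan \cite{Pan} found a geometric proof, which was extended to Shimura curves by Qiu and Su \cite{QS} and to Hilbert modular varieties by Jiang \cite{J1,J2}. Partial classicality of Hilbert forms of small slope is due to Hsu \cite{Hsu}. For $n\geq3$, the results known to us concern points of eigenvarieties and use Taylor--Wiles patching, notably those of Breuil, Hellmann and Schraen \cite{BHS} and of Wu \cite{W1}. The following theorem holds in every rank, with no condition on slopes or on the shape of $\rho_{z,\wp}$. (The cyclotomic character has Sen weight $1$.)

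\begin{theorem}[cf. Thm.~\ref{thm:main}]\label{thm:intro}
Let $z\in\fX$ with $\widehat\Pi(\rho_z)\neq0$. Suppose there is $\tau\in\Sigma\setminus J$ at which the Sen weights of $\rho_{z,\wp}$ are pairwise distinct. The following are equivalent:
\begin{enumerate}
\item $\rho_{z,\wp}$ is $J$-de Rham, with Sen weights $\lambda$ at $J$;
\item $z$ is $J$-classical of weight $\lambda$;
\item $z$ lies in the Zariski closure in $\fX$ of the classical points of weight $\lambda$ at $J$.
\end{enumerate}
\end{theorem}

The weights at $\tau$ need not be integers. When they are, we get for instance:

\begin{corollary}
Suppose $\widehat\Pi(\rho_z)\neq0$ and $\rho_{z,\wp}$ is de Rham with regular weights. Then for every $\tau\in\Sigma$, $\widehat\Pi(\rho_z)$ contains the tensor product of an algebraic representation and a non-zero locally $\tau$-analytic representation.
\end{corollary}

The embedding $\tau$ is essential to our argument, so we prove nothing for $J=\Sigma$, and in particular nothing for $L=\Q_p$. The equivalence of (1) and (3) is the analogue of Ding's conjecture for the whole spectrum of $\bT$; we do not treat refinements.

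The implications $(2)\Rightarrow(3)\Rightarrow(1)$ follow from density and semi-continuity, as in \cite{D1,Sh}. We describe the proof of $(1)\Rightarrow(2)$. Let $V\subset\Pi^{\an}$ be the generalized eigenspace for the infinitesimal character $\lambda$. If $z$ is not $J$-classical, a certain complex of wall-crossings of $V$ is acyclic at $z$. Wall-crossings are indexed by Soergel bimodules. Using the matrix $\nu$ of Fontaine's operator, we define representations $\Psi(N)$ of $G$ for a larger class of modules $N$. This class has an additional symmetry $\Omega_\sigma$ for each $\sigma\in J$: the twist by an eigenline of $\nu_\sigma$. The same construction gives representations $\Psi'(N)$ of the unit group of the division algebra of invariant $1/n$. Cohomology of the Lubin--Tate tower relates them in two ways:
\[
\Psi(N)\ \xrightarrow{\ \text{cohomology at }\sigma\ }\ \Psi'(\Omega_\sigma N)\ \xleftarrow{\ \text{cohomology at }\tau\ }\ \Psi(\Omega_\sigma N).
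\]
The first functor preserves acyclicity, and we show that the second detects it. So the complexes which are acyclic at $z$ are stable under wall-crossing and under the $\Omega_\sigma$. On Euler characteristics these operations generate an affine Hecke algebra, acting on a module which is irreducible by a theorem of Kato. When $\nu(z)=0$ this gives a contradiction.

Several ideas come from elsewhere. The link between Fontaine's operator and intertwining operators is Pan's \cite{Pan} (see also \cite{J2}), and its link with translation functors was found by Ding \cite{D2} and Wu \cite{W2} for $\GL_2(\Q_p)$. Translation functors are compared with twists by line bundles as in \cite{LP}. Our modules $N$ are modelled on the tilting bundles of \cite{BM} and the category of \cite{AJS}. Lemma~\ref{lem:cass} is an analytic version of an argument of Beilinson and Bernstein \cite{BB}. The geometric input is due to Scholze \cite{Sch}, Rodr\'iguez Camargo \cite{RC}, and Dospinescu and Rodr\'iguez Camargo \cite{DRC}.

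In \S\ref{sec:1} we construct $\Omega_\sigma$ and $\Psi$. In \S\ref{sec:2} we study sheaves coming from the Lubin--Tate tower. Neither section uses automorphic forms. In \S\ref{sec:3} we prove Thm.~\ref{thm:intro}. The appendix contains a density lemma.

\section{Wall-crossing and Fontaine's operator}\label{sec:1}
We write an infinitesimal character of $\mathfrak{gl}_n$ as a multiset of $n$ scalars, so that highest weight $(\mu_i)$ gives $\{\mu_i+1-i\}$. Fix $J$ and $\lambda$, and put $\fg:=\fg_J$, with Weyl group $W$.

\subsection{Preliminaries on translation functors}
Let $S:=E[h_{\sigma,i}]_{\sigma\in J,\,1\leq i\leq n}$. We identify its completion $\hS$ at the origin with the completion at $\lambda$ of the centre $Z(\fg)$ of $U(\fg)$, the universal infinitesimal character being $\{\lambda_{\sigma,i}+h_{\sigma,i}\}$. Put $\hU:=U(\fg)\otimes_{Z(\fg)}\hS$.

Let $T$ be the translation functor from $\lambda$ to the most singular character $\{0,\dots,0\}$, and $T'$ the translation back. These are exact and biadjoint. Put $\Theta:=T'T$, and let $\Theta_s$ be the wall-crossing functor for a simple reflection $s$. For a $\hU$-module $V$, the ring $S$ acts on $\Theta V$ by functoriality (variables $h$) and through the centre (variables $x$). This makes $\Theta V$ a module over $R:=S\otimes_{S^W}S$. By \cite{BG,So1} one has $TT'Y\cong S\otimes_{S^W}Y$ and $\Theta_sT'Y\cong S\otimes_{S^s}T'Y$.

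For an $R$-module $N$, put $B_sN:=S\otimes_{S^s}N$, formed with the variables $x$, and $\Psi(N):=N\otimes_R\Theta V$. The preceding formulas give
\begin{equation}\label{eq:psi}
T\Psi(N)\cong N\otimes_STV,\qquad\Theta_s\Psi(N)\cong\Psi(B_sN).
\end{equation}
Put $S_w:=R/(x_{w(i)}-h_i)_i$ and $V_w:=\Psi(S_w)$ for $w\in W$. The module $R$ has a \emph{Bruhat filtration} with graded pieces the $S_w$, where longer elements come first. \emph{Soergel bimodules} are the direct summands of sums of shifts of the graded modules $B_{s_1}\cdots B_{s_k}S_1$.

We call a $\hU$-module $X$ \emph{$T$-presented} if the counit $\Theta X/(x-h)\to X$ is bijective. Such an $X$ is functorially determined by $TX$ with its $S$-action. The class contains the modules $T'Y$ and is stable under cokernels, extensions and direct summands. Hence it consists of the cokernels of maps $T'Y_1\to T'Y_0$. It therefore contains the $\Psi(N)$, and is preserved by projective functors between regular integral characters.

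We call $V$ \emph{injective} if it is an injective $U(\fg)$-module in which every vector is killed by a power of $(h)$. By the Artin--Rees lemma it is then injective over $\hU$.

\begin{lemma}\label{lem:soergel}
Let $V$ be injective.
\begin{enumerate}
\item One has $V_1=V$. If $sw>w$, the counit $\Theta_sV_w\to V_w$ is surjective with kernel $V_{sw}$. The functor $\Psi$ is exact on the Bruhat filtration of $R$.
\item Both $V_w$ and the kernel of $\Theta V\to V_w$ are injective $\hS$-modules.
\item There is a bounded complex $C^\bullet$ of Soergel bimodules, with non-zero class in their split Grothendieck group, such that $\Psi(C^\bullet)$ is a resolution of $V^{\mathrm{fin}}:=\sF_\lambda\otimes\Hom_\fg(\sF_\lambda,V)$.
\end{enumerate}
\end{lemma}
\begin{proof}
This restates known facts on the deformed category $\co$ over $\hS$ \cite{BG,So1,So2,Fi}. We have $\Theta V=\Hom_{\hU}(\sH(R),V)$ for a Harish-Chandra bimodule $\sH(R)$. By injectivity, $\Psi(N)=\Hom_{\hU}(\sH(N),V)$ for finitely generated $N$, where $\sH(N):=\Hom_R(N,\sH(R))$. Under the Bernstein--Gelfand equivalence, $\sH(R)$ is the big projective, the $\sH(S_w)$ are the deformed Verma modules, and Soergel bimodules give the projectives.

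Part (1) then expresses the Verma flags of the big projective and of the wall-crossing of a Verma module. The inclusion of a deformed Verma module in the big projective stays injective modulo $(h)$, so its cokernel is $\hS$-flat. This gives (2). For (3), take a minimal graded projective resolution of $\sF_\lambda$. It is finite, and its class is non-zero since its graded Euler characteristic against the dominant projective is $1$.
\end{proof}

\subsection{Good modules}
Let $\cA\supset S$ be the coordinate ring of the space of tuples $\nu=(\nu_\sigma)_{\sigma\in J}$ of lower triangular matrices, with diagonal entries $h_{\sigma,i}$. All variables have degree $1$. Put $\cR:=R\otimes_S\cA$ and $\cA_w:=S_w\otimes_S\cA$. Let $\cZ\subset\Spec\cA$ be the closed set where some $\nu_\sigma$ is not regular, and $\mathfrak z$ its radical ideal.

For a positive root $\alpha=(\sigma,i<j)$, put $h_\alpha:=h_{\sigma,j}-h_{\sigma,i}$. A superscript $\alpha$ means that all $h_\beta$ with $\beta\neq\alpha$ are inverted. Over $\cA^\alpha$, a unipotent change of basis makes $\nu$ diagonal except for one entry $n_\alpha$, in position $(j,i)$ of $\nu_\sigma$. There $\cZ$ is given by $h_\alpha=n_\alpha=0$. A general triangular matrix with any given diagonal is regular. Hence $\cZ$ has codimension $2$, and each of its points of codimension $2$ lies in some $\Spec\cA^\alpha$.

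Let $w\in W$ with $w\alpha>0$, and $w':=ws_\alpha$. We define two filtered submodules of $\cA_w^\alpha\oplus\cA^\alpha_{w'}$:
\[
\mathrm I_w:=\{(a,b):a\equiv b \bmod h_\alpha\}\supset0\oplus h_\alpha\cA^\alpha_{w'},\qquad
\mathrm{II}_w:=\{(a,b):a\equiv n_\alpha b \bmod h_\alpha\}\supset h_\alpha\cA_w^\alpha\oplus0.
\]
An \emph{$\alpha$-block} is one of these, or a module $\cA_y^\alpha$ with $y\in W$.

\begin{definition}
A \emph{good module} is a graded $\cR$-module $N$ with a finite filtration such that
\begin{enumerate}
\item each graded piece is a shift of some $\cA_w$;
\item for each $\alpha$, the filtered module $N^\alpha$ is a direct sum of $\alpha$-blocks (ignoring degrees and allowing repeated steps).
\end{enumerate}
Its class $[N]\in\Q(q)[W]$ is the sum of the terms $q^kw$, one for each piece $\cA_w$ generated in degree $k$.
\end{definition}
For example, $\cR$ with the Bruhat filtration is good, since $\cR^\alpha=\prod_{w\alpha>0}\mathrm I_w$.

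For $\sigma\in J$, put $\cL_\sigma:=\Coker(\nu_\sigma-x_{\sigma,1}:\cR^n\to\cR^n)$. This is the base change of $\cA^n$ from the ring $\cA[x_{\sigma,1}]\subseteq\cR$, over which $\cR$ is free. So it is free over $\cA$, and invertible over $\cR$ away from $\cZ$. Let $c$ be the cycle $1\mapsto n$, $i\mapsto i-1$ in the $\sigma$-factor of $W$. Let ${}^cN$ denote $N$ with $x_{c(i)}$ acting as $x_i$ did. Put
\[
\widetilde\Omega_\sigma N:={}^c(\cL_\sigma\otimes_\cR N),\qquad\Omega_\sigma N:=\text{the double $\cA$-dual of }\widetilde\Omega_\sigma N.
\]

\begin{proposition}\label{prop:good}
If $N$ is good, then $B_sN$ and $\Omega_\sigma N$ are good, and $\Omega_\sigma$ is exact on the filtration of $N$. On classes, these functors act by
\[
B_s(y)=B_s(sy)=y+q\,sy\quad(y<sy),\qquad\Omega_\sigma(w)=q^{1-w_\sigma^{-1}(1)}\,cw.
\]
\end{proposition}
\begin{proof}
The module $B_s\cA_y=B_s\cA_{sy}$ has quotient $\cA_y$, with kernel $\cA_{sy}$ generated in degree $1$. We refine the filtration of $B_sN$ accordingly. Consider an $\alpha$-block supported on $\{w,w'\}$. If $sw=w'$, then $S^s$ acts on it by scalars from $\cA^\alpha$. So its filtration splits over $S^s\otimes\cA^\alpha$, and $B_s$ turns it into a sum of copies of $\mathrm I_w$. Otherwise the root of $s$ acts invertibly and $sw\alpha>0$. Then $B_s$ gives the sum of the block and a block of the same kind supported on $\{sw,sw'\}$.

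We turn to $\Omega=\Omega_\sigma$. Let $k=w_\sigma^{-1}(1)$. The matrix $\nu_\sigma$ has a left eigenvector for $h_{\sigma,k}$ whose $k$-th entry is $\prod_{i<k}(h_{\sigma,k}-h_{\sigma,i})$. Its entries are polynomials of degree $k-1$ with no common factor. Hence $\Omega\cA_w$ is $\cA_{cw}$, generated in degree $1-k$.

Next consider $\mathrm I_w$ and $\mathrm{II}_w$. If $\alpha$ is not of the form $(\sigma,k<j)$, then $\cL_\sigma$ is free of rank one over the corresponding factor of $\cR^\alpha$, and $cw\alpha>0$. So $\Omega$ preserves the kind of the block. If $\alpha=(\sigma,k<j)$, then $cw'\alpha>0$, and the corresponding factor of $\cL_\sigma$ is $\{(a,b):b\equiv n_\alpha a\}$. This gives $\Omega\,\mathrm I_w=\mathrm{II}_{cw'}$. The product of this module with $\mathrm{II}_w$ is generated by $(n_\alpha,n_\alpha)$, $(h_\alpha,0)$ and $(0,h_\alpha)$. Its double dual is $\{a\equiv b\}$, so $\Omega\,\mathrm{II}_w=\mathrm I_{cw'}$. In each case the submodule and quotient are free, and are therefore the images under $\Omega$ of the original ones.

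It remains to prove exactness. Let $N_1\subset N$ be the last proper step; by induction $\Omega N_1$ is free. Since $\Omega N$ is the module of sections of $\widetilde\Omega N$ away from $\cZ$, there is an exact sequence
\[
0\to\Omega N_1\to\Omega N\to\Omega(N/N_1)\to Q\to0
\]
with $Q$ supported on $\cZ$. By the computation on blocks, an associated prime $\fq$ of $Q$ has height at least $3$. Localize at $\fq$, with residue field $\kappa$. As $\Omega N$ is reflexive, $\Hom(\kappa,Q)$ embeds in $\Ext^2(\kappa,\Omega N_1)=0$. So $Q=0$.
\end{proof}

\begin{proposition}\label{prop:kato}
Let $C^\bullet$ be as in Lemma~\ref{lem:soergel}~(3). There is a composite $\mathsf B$ of functors $B_s$ and $\Omega_\sigma$ such that the fibre of $\mathsf B(C^\bullet\otimes_S\cA)$ at $\nu=0$ is not acyclic.
\end{proposition}
\begin{proof}
We first show that $\Q(q)[W]$ is absolutely irreducible under the operators of Prop.~\ref{prop:good}. We may assume $|J|=1$. The operators $\mathsf t_i:=B_{s_i}-1$ define the regular representation of the finite Hecke algebra. From the formulas one reads $\Omega\mathsf t_{i+1}=\mathsf t_i\Omega$ for $i\leq n-2$, and $\Omega^2\mathsf t_1=\mathsf t_{n-1}\Omega^2$. So the affine Hecke algebra of $\GL_n$ acts. Its Bernstein generators are
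\[
X_j=q^{1-j}\,\mathsf t_j^{-1}\cdots\mathsf t_{n-1}^{-1}\,\Omega\,\mathsf t_1\cdots\mathsf t_{j-1}.
\]
We have $\Omega\mathsf t_1\cdots\mathsf t_{j-1}(1)=s_{n-1}\cdots s_j$, hence $X_j(1)=q^{1-n}\cdot1$ for all $j$. Thus $\Q(q)[W]$ is a principal series module with all parameters equal. It is absolutely irreducible by Kato's theorem \cite{Ka}.

Let $\varepsilon$ be the linear form with $\varepsilon(w)=1$ for all $w$. For good $N$, $\varepsilon[N]$ is the graded dimension of the fibre at $0$. Choose one reduced word for each element of $W$. The resulting modules $B_{s_1}\cdots B_{s_k}S_1$ form a basis of the split Grothendieck group, and their classes in $\Q(q)[W]$ are triangular. So $C^\bullet$ defines a non-zero $\xi\in\Q(q)[W]$. By irreducibility, $\varepsilon(\mathsf B\xi)\neq0$ for some $\mathsf B$. This is the graded Euler characteristic of the fibre in question.
\end{proof}

\subsection{Exactness of $\Psi$}
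Let $V$ be injective, with a commuting action of $\cA$ extending that of $S$. For an $\cR$-module $N$, put $\Psi(N):=N\otimes_\cR\Theta V$. Then \eqref{eq:psi} holds with $\otimes_\cA$ in place of $\otimes_S$. Consider the condition
\begin{equation}\label{eq:N}
\text{for each $\alpha$ there is $g\in\hS\setminus(h_\alpha)$ such that $g\mathfrak z$ kills the kernel of the unit $V\to\Theta V$.}
\end{equation}

\begin{proposition}\label{prop:exact}
If \eqref{eq:N} holds, then $\Psi$ is exact on the filtration of every good module $N$. In particular, $\Psi(N)$ is a successive extension of modules $V_w$.
\end{proposition}
\begin{proof}
We pass to full linear duals, and put $P(N):=\Psi(N)^*=\Hom_\cR(N,(\Theta V)^*)$. Localizations are taken over $\hS$, acting through $h$. Let $\cA_y\subset N$ be the first step, and $N_1:=N/\cA_y$. By induction it suffices to show that $Q:=\Coker(P(N)\to P(\cA_y))$ is zero. By \eqref{eq:psi} we have $TQ=0$.

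We claim that $Q$ vanishes at primes of height at most $1$. At a prime containing no $h_\alpha$, the filtration splits. At $(h_\alpha)$, we may replace $N$ by a block. The block $\mathrm I_w$ is a filtered summand of $\cR^\alpha$, so Lemma~\ref{lem:soergel}~(1) applies to it. The block $\mathrm{II}_w$ is the push-out of the inclusion $\iota_w:h_\alpha\cA_w^\alpha\oplus0\to\mathrm I_w$ along multiplication by $n_\alpha$. So we need $n_\alpha$ to kill $Q_w:=\Coker P(\iota_w)$. For $w=1$, $P(\iota_1)$ is a component of the dual of the unit, up to an invertible scalar, and the other components vanish. As $n_\alpha\in\mathfrak z\cA^\alpha$, this case is \eqref{eq:N}. If $sw<w$, then $sw\alpha>0$ and $\iota_w$ is a direct summand of $B_s\iota_{sw}$. So $Q_w$ is a summand of $\Theta_sQ_{sw}$, and the claim follows by induction.

Suppose $Q\neq0$, and localize at an associated prime, with residue field $\kappa$. Its height is at least $2$. Since $P(N)$ is the kernel of a map of flat $\hS$-modules, $\Ext^1(\kappa,P(N))=0$. Hence
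\[
0\neq\Hom(\kappa,Q)\hookrightarrow\Ext^2(\kappa,P(N_1))=\Ext^2(\kappa,\hS)\otimes_{\hS}P(N_1).
\]
The right side is a successive extension of modules $V_w^*\otimes\kappa$. By Lemma~\ref{lem:soergel}~(2) these embed in $\Theta(V^*\otimes\kappa)$. By adjunction, the latter has no non-zero submodule killed by $T$. But $T$ kills the left side, a contradiction.
\end{proof}

\section{The Lubin--Tate tower}\label{sec:2}
Let $\sC$ be the category of countable inductive systems of admissible locally analytic representations of $G$. We regard its objects as inductive systems of Banach spaces, and perform all constructions termwise. A complex of such systems is called acyclic if its inductive limit is. By the theorems of Baire and Banach, the cycles at each stage then become boundaries, with bounded primitives, at a later stage. So acyclicity is preserved by completed tensor product with a Banach space.

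\subsection{Preliminaries on Sen theory}\label{sec:sen}
Fix $\sigma\in\Sigma$. Let $\breve E$ be the completed maximal unramified extension of $E$, and $C$ its completed algebraic closure. Let $G'$ be the unit group of the division algebra over $L$ of invariant $1/n$. We identify $\Lie G'\otimes E$ with $\Lie G\otimes E$. Let $\cM$ be the Lubin--Tate space of infinite level, base changed to $C$ through $\sigma$. It is a $G$-torsor over $\bP:=\bP^{n-1}_C$, and a $G'$-torsor over Drinfeld's space $\bH$. An object $X$ of $\sC$ descends to a pro-\'etale sheaf $\cF_X$ on $\bP$. We normalize the action so that the standard representation gives the Tate module.

On $\bP$ we have the $G'$-equivariant sequence $0\to\cQ\to\Std_\sigma\otimes\co\to\co(1)\to0$. Up to a Tate twist, the Hodge--Tate filtration of $\cF_{\Std_\sigma}\otimes\hco$ has the same two pieces in the opposite order. The line in it defines the map to $\bH$. Let $\fn^0\subset\fg_\sigma\otimes\hco$ be the nilradical of the stabilizer of this line, and $\fm=\mathfrak{gl}_1\times\mathfrak{gl}_{n-1}$ the Levi quotient. For $\sigma'\neq\sigma$ one has $\cF_{\Std_{\sigma'}}\otimes\hco=\Std_{\sigma'}\otimes\hco$. For every algebraic representation $\sF$, the crystalline comparison gives
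\begin{equation}\label{eq:crys}
\cF_\sF\otimes_E\bB_{\dR}\cong\sF\otimes_E\bB_{\dR},
\end{equation}
where $G'$ acts algebraically and $\Gal_{\breve E}$ trivially on the right-hand $\sF$.

Let $\eta$ be the projection from the pro-\'etale to the analytic site of $\bP$. Put
\[
\cH^i(X):=R^i\eta_*(\cF_X\hot_E\hco),\qquad\cH:=\cH^0.
\]
We use the following results.
\begin{itemize}
\item[(S1)] (\cite{RC}, and the computation of the geometric Sen operator in \cite{DRC}.) Let $Y\subset\bP$ be an affinoid with a toric chart, over which $\cM$ reduces to a compact subgroup. Let $(Y_m)$ be the toric tower, with group $\Gamma$. Then $\cF_X\hot\hco$ descends to an inductive system $\Sen(X)$ of projective Banach modules over the $\co(Y_m)$, with locally analytic $\Gamma$-action. Its $\Gamma$-cohomology is $R\Gamma(Y,\cF_X\hot\hco)$, and $\Lie\Gamma$ acts through an isomorphism $\Lie\Gamma\otimes\hco\cong\fn^0$. One has $\cH^i(X)=\eta_*H^i(\fn^0,\cF_X\hot\hco)$.
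\item[(S2)] (\cite{DRC}.) The group $G'$ acts locally analytically on $\cH(X)$, and on the cohomology of $\cF_X\hot\bB^+_{\dR}/t^k$. The nilradical $\mathcal Hom(\co(1),\cQ)\subset\fg_\sigma\otimes\co_\bP$ kills $\cH(X)$. The two resulting actions of $Z(\fm)$ on $\cH(X)$, from $G$ and from $G'$, agree. So do those of $Z(\fg_{\sigma'})$ for $\sigma'\neq\sigma$. The sheaf $\cH(X)$ has an arithmetic Sen operator, equal to the generator $a$ of $\mathfrak{gl}_1$.
\item[(S3)] Let $\pi$ be an admissible unitary Banach representation, and $\cS^i(\pi):=H^i(\bP,\cF_\pi)$ Scholze's functor. Then $H^i(\bP,\cF_{\pi^{\an}}\hot\bB_{\dR}^+/t^k)\cong\cS^i(\pi)^{\an}\hot B_{\dR}^+/t^k$. This is Scholze's primitive comparison theorem \cite{Sch}, combined with the equality of the derived locally analytic vectors for $G$ and $G'$ in period sheaves on $\cM$ \cite{DRC}.
\end{itemize}

We write a character of $Z(\fm)$ as $(a;\mathbf b)$, normalized to lie over the infinitesimal character $\{a\}\cup\mathbf b$. We call it a \emph{type}. If $Z(\fg_\sigma)$ acts on $X$ with generalized character $\{\mu_1,\dots,\mu_n\}$, with distinct entries, then $\cH^i(X)=\bigoplus_j\cH^i_j(X)$, where $a$ has generalized eigenvalue $\mu_j$ on $\cH^i_j$.

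Suppose $X$ is a finite sum of objects with integral generalized characters at $\sigma$, and $\cH^{>0}(X)=0$. Following Fontaine \cite{Fo}, put for $m\gg0$
\[
\mathbf D(X):=R\Gamma\Big(\Gal_{\breve E},R\Gamma\big(\bP,\cF_X\hot t^{-m}\bB_{\dR}^+/t^m\bB^+_{\dR}\big)[\log t]\Big)\hot_{\breve E}C.
\]
It carries the $t$-adic filtration and the operator $\nu:=-\partial/\partial\log t$. By (S2) and the theorem of Tate and Sen, its $k$-th graded piece is the cohomology of the summand of $\cH(X)$ where $a$ has generalized eigenvalue $-k$, and $\nu$ acts there as $a+k$. In particular $\mathbf D(X)$ does not depend on $m$. The two lattices in \eqref{eq:crys} are commensurable, so
\begin{equation}\label{eq:Dtensor}
\mathbf D(X\otimes\sF)\cong\mathbf D(X)\otimes\sF,
\end{equation}
compatibly with $G'$ and $\nu$.

Let $U$ be the enveloping algebra of $\Lie G\otimes E$, and $\fn\subset\fg_\sigma$ the nilradical attached to a fixed line.

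\begin{lemma}\label{lem:acyc}
Suppose $\pi|_K\cong\cC(K,E)^r$ for a compact open subgroup $K$. Then $\pi^{\an}$ is an injective $U$-module. Let $\sH$ be a finitely generated Harish-Chandra $U$-bimodule on which $Z(\fg_\sigma)$ acts finitely. If the homology $H_i(\fn,\sH)$, for the right action, has no component of a given type, then neither has $\cH^i(\Hom_U(\sH,\pi^{\an}))$.
\end{lemma}
\begin{proof}
Let $\mathbb G_r$ be the affinoid congruence subgroups of $G$, and $\co_1:=\varinjlim_r\co(\mathbb G_r)$. The duals of $\cC^{\an}(K)$ and $\co_1$ are Fr\'echet--Stein algebras whose Banach pieces are flat over $U$ \cite{SS,AW}. Dualizing finite free resolutions shows that both modules are injective. In particular $H^i(\fn,\Hom_U(\sH,\co_1))=\Hom_U(H_i(\fn,\sH),\co_1)$.

Put $X_r:=\Hom_U(\sH,\co(\mathbb G_r))$. By Baire's theorem, for some $r'$ the restriction $X_r\to X_{r'}$ kills the given component of $H^i(\fn,-)$. This remains true after $\hot B$, for any perfectoid $C$-algebra $B$. The restriction commutes with conjugation by $\GL_n(B^\circ)$, and $\fn^0$ is locally conjugate to $\fn$ under this group. So we may replace $\fn$ by $\fn^0$. Finally, $\Hom_U(\sH,\pi^{\an})$ is an inductive limit of finite sums of copies of $X_r$. The transition maps are built from restrictions and left translations, which commute with the action of $U$. We conclude by (S1).
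\end{proof}

\subsection{Twisting by line bundles}
A \emph{twisted sheaf} is an $\co_\bP$-module $\cE$ with a compatible action of $\fg_\sigma$, killed by $\mathcal Hom(\co(1),\cQ)$, on which $Z(\fm)$ acts with a generalized character, its type. For an algebraic representation $\sF$, the sheaf $\cE\otimes\sF$ is filtered by sheaves $\cE\otimes\cW$, with $\cW$ irreducible homogeneous bundles. Translation functors for $\fg_\sigma$ apply to these sheaves and commute with cohomology. Tensoring with the $\cW$ defines translation functors for $\fm$.

\begin{lemma}\label{lem:twist}
Fix a type $(a;\mathbf b)$ with $n$ distinct entries. There is an exact functor $\cE\mapsto\cE^\flat$ on twisted sheaves of this type with the following properties.
\begin{enumerate}
\item It is a composite of steps $\cE\mapsto\Ker(\Theta_s\cE\to\cE)$, in which the counit is surjective. There is one step for each entry of $\mathbf b$ in $a-\Z_{>0}$, and $s$ is the wall between the distinguished entry and the next smaller one.
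\item For $m\gg0$, $\cE(-m)$ is the image of $\cE^\flat$ under a translation equivalence.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $b=a-k$ be the next smaller entry. Translation to the wall is a summand of $\cE\otimes\Sym^k\Std^\vee$. By the usual lemma on extremal weights \cite[2.10]{Ja}, only the subsheaf $\cE(-k)$ contributes. Translation back is a summand of $\cE(-k)\otimes\Sym^k\Std$, and two pieces contribute. One is the quotient $\cE$. The map to it is induced by the evaluation pairing, so it is the counit. The other is a summand of $\cE(-k)\otimes\Sym^k\cQ$, namely the $\fm$-translate of $\cE$ in which $a$ and $b$ are exchanged.

Iterating, we get an $\fm$-translate $\cE^\flat$ of $\cE$ whose distinguished entry is the smallest in its class modulo $\Z$. For $m\gg0$ its type lies in the same chamber as $(a-m;\mathbf b)$. Translation to this point again has a single contribution. It is the $\fm$-translate of $\cE$ of type $(a-m;\mathbf b)$, which is $\cE(-m)$.
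\end{proof}

\subsection{Detecting acyclicity}
\begin{proposition}\label{prop:detect}
Let $X^\bullet$ be a bounded complex in $\sC$, on which $Z(\fg_\sigma)$ acts with a generalized character having distinct entries. Suppose $\cH^{>0}(X^j)=0$ for all $j$. If $R\Gamma(\bP,\cH(X^\bullet))=0$, then $X^\bullet$ is acyclic.
\end{proposition}
\begin{proof}
Lemma~\ref{lem:twist}, applied to each type, gives $R\Gamma(\bP,\cH(X^\bullet)(-m))=0$ for $m\gg0$. Let $B$ be a perfectoid $C$-algebra with a point of $\cM(B)$, and let $y\in\bP(B)$ be its image. The period map to $\bP$ has local sections at finite level. So, working $v$-locally, we may assume that $y$ lands in the interior of an affinoid $Y\subset\mathbb A^{n-1}$ as in (S1), and lifts to the toric tower.

Let $\mathrm{Kos}$ be the Koszul complex of the $n-1$ linear forms over $B$ defining $y$, twisted by $\co(-m)$. Complete $Y$ to a finite affinoid cover whose other members miss the image of $y$. Apply $\hot B$ to the complexes computing cohomology on this cover. We find that $\cH(X^\bullet)\hot\mathrm{Kos}$ has no hypercohomology. Now $\mathrm{Kos}$ is contractible on the other members, and resolves $B$ on $Y$. Therefore
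\[
R\Gamma\big(\Gamma,\Sen(X^\bullet)\hot_{\co(Y),y}B\big)=0.
\]
The algebras $\co(Y_m)\otimes_{\co(Y)}B$ are split. By Shapiro's lemma, the left side is the limit of the cohomology of $X^\bullet\hot B$ over small open subgroups of $\Gamma$. This is $R\Gamma(\fn^0,X^\bullet\hot B)$. As $\cM\to\bH$ is a $v$-cover, the next lemma applies.
\end{proof}

\begin{lemma}\label{lem:cass}
Let $X^\bullet$ be a bounded complex in $\sC$. If the Chevalley--Eilenberg complex $C^\bullet(\fn^0,X^\bullet\hot\hco)$ of $v$-sheaves on $\bH$ is acyclic, then so is $X^\bullet$.
\end{lemma}
\begin{proof}
For a full flag $\Lambda=(\Lambda_1\subset\dots\subset\Lambda_n)$ over a Banach $C$-algebra $B$, let $\fn_\Lambda$ be the nilradical of its stabilizer, and $\cK(\Lambda):=C^\bullet(\fn_\Lambda,X^\bullet\hot B)$. Call an open subset of the flag variety \emph{null} if $\cK$ is acyclic on it as a complex of $v$-sheaves. The terms of $\cK$ have no higher cohomology on affinoid perfectoids. So $\cK(\Lambda)$ is then acyclic for every point $\Lambda$ of this open set with $B$ perfectoid, or with $B$ a direct summand of a perfectoid $B$-algebra.

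Let $\cU_j$ be the open set where $\Lambda_j$ lies in no hyperplane defined over $\sigma(L)$. By hypothesis and the Hochschild--Serre spectral sequence, $\cU_1$ is null. We show that if $\cU_j$ is null, so is $\cU_{j+1}$.

Let $\Lambda\in\cU_{j+1}(B)$ with $B$ perfectoid, and let $\gamma$ be a cocycle of $\cK(\Lambda)$. We work near a point $u$ of the Berkovich spectrum of $B$. The flags which differ from $\Lambda$ only in position $j$ form a line $\bP^1_B$. Let $Z$ be the closed complement of $\cU_j$ in it. The fibre $Z_u$ consists of the subspaces $H\cap\Lambda_{j+1}$, for the rational hyperplanes $H\supset\Lambda_{j-1}$. It is thus a compact set of rational points over the residue field of $u$. So after shrinking we can choose a coordinate $\zeta$ for which $\Lambda$ is the section $0$ and the section $\infty$ misses $Z$. Write the flag at $\zeta$ as $\exp(\zeta e)\Lambda$. If $\mathfrak u$ is the nilradical of the parabolic subalgebra attached to the line, then the nilradical at $\infty$ is $\mathfrak u\oplus Be$.

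The element $e$ acts on the complex of sheaves $\cK$ on $\bP^1_B$ by the Lie derivative. Let $\cK^e$ be the fibre of this endomorphism. There is an exact sequence
\[
0\to C^{\bullet-1}(\mathfrak u,X^\bullet\hot B)\hot\co(2)\to\cK\to C^\bullet(\mathfrak u,X^\bullet\hot B)\hot\co\to0,
\]
and $e$ is nilpotent on the sections of $\co$ and $\co(2)$. Hence $R\Gamma(\bP^1_B,\cK^e)$ is a successive extension of shifts of $C^\bullet(\mathfrak u\oplus Be,X^\bullet\hot B)$. This is the value of $\cK$ at $\infty$, so it is acyclic.

The series $\exp(\zeta e)\gamma$ converges on a small disc $\Delta=\{|\zeta|\leq\epsilon\}$. As $Z_u$ is compact, we can choose $\epsilon$ and shrink again so that the circle $|\zeta|=\epsilon$ misses $Z$. Then $\cK$ is acyclic on the circle. By Mayer--Vietoris, $\cK^e(\Delta)$ is a direct summand of $R\Gamma(\bP^1_B,\cK^e)$, so it is acyclic. Our series is a cocycle killed by $e$, hence a coboundary in $\cK(\Delta)$. Evaluating at $\zeta=0$ shows that $\gamma$ is a coboundary near $u$. So $\cU_{j+1}$ is null.

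Thus the whole flag variety $\cU_n$ is null. Let $d$ be its dimension, and twist $\cK$ by the canonical bundle. For a single object $X$, the $i$-th term becomes the tensor product of $X$ with the sheaf of $(d-i)$-forms. The Hodge cohomology of the flag variety is concentrated on the diagonal. So the hypercohomology sits in degree $d$, and is a successive extension of $n!$ copies of $X\hot C$. This is an exact functor of $X$ which vanishes only if $X$ does. Applied to $X^\bullet$ it gives an acyclic complex, so $X^\bullet$ is acyclic.
\end{proof}

\section{Partial classicality}\label{sec:3}
\subsection{Setup and notations}\label{sec:setup}
Let $F_0$ be an imaginary quadratic field in which $p$ splits. Let $\mathbf G'$ be a unitary similitude group over $\Q$, attached to a division algebra of degree $n$ over $FF_0$, with similitude factor in $\mathbb G_m$. We assume that it has a factor $G'$ at $\wp$, signature $(1,n-1)$ at one real place, and signature $(0,n)$ at the others. Its Shimura varieties are uniformized by the Drinfeld tower \cite[Thm.~6.50]{RZ}. Let $\mathbf G$ be the definite inner form which occurs in the uniformization; it has the factor $G$ at $\wp$. Fix a sufficiently small level $K^\wp$.

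We localize at a maximal ideal whose Galois representation $\overline\rho$ is absolutely irreducible, not induced over $\overline{\mathbb F}_p$, and decomposed generic in the sense of \cite{CS}. Let $\Pi$, $\bT$ and $\fX$ be as in the introduction. Let $\rho$ be the Galois representation over $\bT$, normalized to be the one in the cohomology of the Shimura varieties. We only use the following properties.
\begin{itemize}
\item[(G1)] One has $\cS^i(\Pi)=0$ for $i\neq n-1$, and $\cS^{n-1}(\Pi)\cong\rho_\wp\otimes_\bT\Pi'$ for an admissible Banach representation $\Pi'$ of $G'$ with an action of $\bT$.
\item[(G2)] The restrictions of $\Pi$ and $\Pi'$ to small compact open subgroups $K$ are finite sums of copies of $\cC(K,E)$.
\item[(G3)] The algebra $\bT$ acts semi-simply on the locally algebraic vectors of $\Pi$. If $z$ is classical of weight $\mu$, then $\rho_{z,\wp}$ is de Rham with Sen weights $\mu$.
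\end{itemize}
Indeed, by uniformization $\cS^i(\Pi)$ is the completed cohomology of the Shimura varieties. Their localized cohomology with torsion coefficients is concentrated in the middle degree \cite{Boy,CS}, which also gives (G2) for $\Pi'$. For the factorization in (G1), see \cite[\S\S5--6]{Sch} and \cite[Thms.~1.1, 1.2]{Liu}. (Liu allows similitude factors in $F^\times$. We take them in $\Q^\times$ to ensure (G2); the proofs are the same.) For (G3), see \cite{HT}.

\begin{theorem}\label{thm:main}
Let $z\in\fX(E)$ with $\widehat\Pi(\rho_z)\neq0$. Suppose $\rho_{z,\wp}$ is $J$-de Rham with Sen weights $\lambda$ at $J$, and has pairwise distinct Sen weights at some $\tau\notin J$. Then $z$ is $J$-classical of weight $\lambda$.
\end{theorem}
Together with Prop.~\ref{prop:nec}~(1) below, this gives Thm.~\ref{thm:intro}. We enlarge $E$ so that it contains the Sen weights of $z$.

\subsection{Partially de Rham families}
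The action of $\bT$ on $\Pi^{\an}$ extends continuously to $\co(\fX)$. On each Banach piece it factors through an affinoid of $\fX$. By (G3) and the density of locally algebraic vectors, the centre of $U$ acts through the map to $\co(\fX)$ given by the Sen polynomials \cite{DPS}. By (S2) and (S3), the same holds for $\Pi'^{\an}$.

Let $A$ be the completion of $\co(\fX)$ along the locus where the Sen weights at $J$ are $\lambda$. It is an $\hS$-algebra. On the infinitesimal neighbourhoods of this locus, $D_{\mathrm{pdR}}(\rho_\wp)_\sigma$ is a vector bundle of rank $n$ for $\sigma\in J$. It has a full filtration, stable under Fontaine's operator $\nu_\sigma$, and $\nu_\sigma$ acts as $h_{\sigma,i}$ on the graded piece of index $-\lambda_{\sigma,i}$ (see \cite{BC} and the appendix of \cite{W2}). As $\fX$ is quasi-Stein, we can choose global sections which form a basis adapted to the filtration at $z$. They form such a basis after inverting some $f\in A$ with $f(z)\neq0$. The matrices of the $\nu_\sigma$ define a map of $S$-algebras $\cA\to A[1/f]$. The hypothesis that $\rho_{z,\wp}$ is $J$-de Rham means that $\nu(z)=0$.

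Let $V^\circ\subset\Pi^{\an}$ be the generalized eigenspace for the infinitesimal character of $z$ at $J\cup\{\tau\}$. Put $V:=V^\circ[1/f]$, an object of $\sC$. Define $V'$ in the same way from $\Pi'^{\an}\hot_EC$. By Lemma~\ref{lem:acyc} and the Artin--Rees lemma, both are injective $\fg$-modules, and both carry an action of $\cA$. Let $\Psi$ and $\Psi'$ be the associated functors.

\begin{proposition}\label{prop:nec}
(1) The implications $(2)\Rightarrow(3)\Rightarrow(1)$ of Thm.~\ref{thm:intro} hold.

(2) The module $V$ satisfies \eqref{eq:N}.
\end{proposition}
\begin{proof}
For $y\in\fX$, let $\delta_m(y)$ be the dimension of the kernel of the connection on $t^{-m}D^+_{\mathrm{dif}}/t^mD^+_{\mathrm{dif}}$, for the $\sigma$-component of $\mathrm{ad}\,\rho_{y,\wp}$. Over an affinoid this connection is an endomorphism of a vector bundle \cite{BC}. So $\delta_m\geq k$ is a Zariski-closed condition, given by minors. Over the completed local ring at a point of weight $\lambda$, and for $m>\lambda_{\sigma,1}-\lambda_{\sigma,n}$, the endomorphism is the direct sum of $\mathrm{ad}\,\nu_\sigma$ and an invertible map.

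(1) By Lemma~\ref{lem:dense}, a function vanishing at the classical points of weight $\lambda$ at $J$ kills $\Hom_\fg(\sF_\lambda,\Pi^{\an})$. This gives $(2)\Rightarrow(3)$. At these points $\delta_m=n^2$. So on their closure $\nu_\sigma$ is scalar and nilpotent, hence zero. This gives $(3)\Rightarrow(1)$.

(2) Let $\alpha=(\sigma,i<j)$ and $k:=\lambda_{\sigma,i}-\lambda_{\sigma,j}$. Let $I\subset U(\fg_\sigma)$ be the common annihilator of the $\sF_\mu$ with $\mu_1-\mu_2=k$. Let $\fX_k$ be the reduced Zariski closure of the classical points whose weight at $\sigma$ has this form. By Lemma~\ref{lem:dense}, the ideal of $\fX_k$ kills $\Pi^{\an}[I]$. These points are de Rham and have two weights at distance $k$. So $\delta_m\geq n+2$ on $\fX_k$ for $m>k$. Hence $\nu_\sigma$ is not regular at any prime of a completed local ring of $\fX_k$ at a point of weight $\lambda$. These rings are reduced, so $\mathfrak z$ vanishes in them. Thus $\mathfrak z$ kills $V[I]$.

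The kernel of $V\to\Theta V$ is $V[I']$, where the ideal $I'$ is the image of the counit $\sH(R)\to\hU$. It contains $\prod_\beta h_\beta$, and $T(\hU/I')=0$. Let $\kappa$ be the residue field of $\hS$ at $(h_\alpha)$. The central character of $\hU\otimes\kappa$ is regular, with integral Weyl group $\{1,s_\alpha\}$. So this algebra has at most one non-zero proper two-sided ideal \cite[\S4]{BG}. The image of $I'$ in it is non-zero, since $T(\hU\otimes\kappa)\neq0$. The image of $I$ generates a proper ideal, by Lemma~\ref{lem:dense}~(1). As the localization of $I'$ at $(h_\alpha)$ contains $h_\alpha$, it contains $I$. So $gI\subseteq I'$ for some $g\notin(h_\alpha)$, and $gV[I']\subseteq V[I]$.
\end{proof}

\subsection{Cohomology of $\Psi(N)$}
Call an object of $\sC$ \emph{elementary} if it is $\Hom_{\hU}(\sH,V)$ for a finitely generated Harish-Chandra $\hU$-bimodule $\sH$. The objects $\Theta V$ and $\Theta_{s_1}\cdots\Theta_{s_k}V_w$ are elementary. So are the kernels, images and cokernels of maps induced by maps of bimodules.

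\begin{lemma}\label{lem:elem}
Let $X$ be elementary.
\begin{enumerate}
\item At the embedding $\tau$, one has $\cH^{>0}(X)=0$.
\item At an embedding $\sigma\in J$, one has $\cH_1^{>0}(X)=0$.
\item At $\sigma\in J$, one has $\cH^{>0}(V\otimes\sF)=0$ for all $\sF$. The sheaf $\cH(V\otimes\sF)$ is filtered by sheaves $\cH(V)\otimes\cW$, and is divisible by every non-zero $g\in S$.
\end{enumerate}
\end{lemma}
\begin{proof}
We apply Lemma~\ref{lem:acyc} to the quotients of $\sH$ by powers of the maximal ideals of the centre, and pass to the limit. Since $U(\mathfrak{gl}_n)$ is free over $Z(\mathfrak{gl}_n)\otimes U(\fn)$, we get (1), and also $\cH^{>0}(V)=\cH^{>0}(V[g])=0$ at $\sigma$. Then (3) follows from the Hodge--Tate filtration of $\cF_\sF\otimes\hco$.

For (2), consider the component of $H_i(\fn,\sH)$ with $a=\lambda_{\sigma,1}$. Its adjoint $\fm$-action is locally finite. On such modules, tensoring with the dominant deformed Verma module of $\fm$ is exact and faithful \cite[\S5]{BG}. The result is the $i$-th Tor of $\sH$ with the dominant deformed Verma module of $\fg_\sigma$. This vanishes for $i>0$, by the same theorem for $\fg_\sigma$.
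\end{proof}

Fix $\sigma\in J$. For $X$ of generalized character $\lambda$ with $\cH_1^{>0}(X)=0$, put
\[
\omega^i(X):=H^i\big(\bP,\cH_1(X)^\flat\big),\qquad\omega:=\omega^{n-1}.
\]
Short exact sequences of such objects give long exact sequences. The analytic site of $\bP$ has cohomological dimension $n-1$, so $\omega$ is right exact on them. By Lemma~\ref{lem:twist}~(1), $T\cE^\flat\cong T\cE$, and the central action on $\cH_1(X)^\flat$ is the functorial one twisted by $c$.

\begin{lemma}\label{lem:pres}
Let $X$ be a direct summand of some $V\otimes\sF$, of generalized character $\lambda$. Then $\omega^i(X)=0$ for $i<n-1$, and $\omega(X)$ is $T$-presented.
\end{lemma}
\begin{proof}
By (G1), (S2) and (S3), we have $R\Gamma(\bP,\cH_j(V))\cong V'[1-n]$ for each $j$. (By injectivity, $V$ and $V'$ are the limits of the same Koszul complexes on $\Pi^{\an}$ and $\Pi'^{\an}\hot C$.) Lemmas \ref{lem:twist}~(1) and \ref{lem:soergel}~(1) then give
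\[
R\Gamma(\bP,\cH_j(V)^\flat)\cong V'_{s_{n-1}\cdots s_j}[1-n].
\]
Say that a sheaf has property $(*)$ if its cohomology is concentrated in degree $n-1$ and is $T$-presented. By Lemma~\ref{lem:twist}~(2), $\cH_j(V)(-m)$ has $(*)$ for $m\gg0$. So has every summand with regular infinitesimal character of $\cH_j(V)(-m)\otimes\sF'$, for any $\sF'$.

For $m$ large with respect to $\sF'$, the centre separates the different values of $a$ in this tensor product. So it is the direct sum of the sheaves $\cH_j(V)(-m)\otimes\cW$, with $\cW$ occurring in $\sF'$. Every $\cW$ occurs in some $\sF'$. By Lemma~\ref{lem:elem}~(3), $\cH_1(X)(-m)$ is therefore a summand of a successive extension of sheaves with $(*)$, for $m\gg0$. So it has $(*)$, and so has $\cH_1(X)^\flat$.
\end{proof}

\begin{proposition}\label{prop:omega}
Let $N$ be a direct summand of a good module.
\begin{enumerate}
\item At $\sigma\in J$, one has $\cH_1^{>0}(\Psi N)=0$ and $R\Gamma\big(\bP,\cH_1(\Psi N)^\flat\big)\cong\Psi'(\Omega_\sigma N)[1-n]$.
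\item At $\tau$, one has $\cH^{>0}(\Psi N)=0$ and $R\Gamma\big(\bP,\cH(\Psi N)\big)\cong\Psi'(N)^{\oplus n}[1-n]$.
\end{enumerate}
The isomorphisms are $\bT$-linear and functorial in $N$.
\end{proposition}
\begin{proof}
(1) We omit $\sigma$ from the notation.

\textbf{Step 1: $N=\cR$.} By (G1) and (S3), $\mathbf D(V)=V'^{\,n}[1-n]$, with Fontaine's operator given by the matrix $\nu$. The centres for $G$ and $G'$ act in the same way on the graded pieces of $\mathbf D$. So \eqref{eq:Dtensor} gives
\[
H^{n-1}\mathbf D(\Theta V)\cong(\Theta V')^n.
\]
On this space $x_i$ acts both by functoriality and through the centre. The two actions commute, their difference is nilpotent, and both satisfy $\prod_j(x_i-h_j)=0$. So the difference is killed by a power of $\prod h_\alpha$. It is zero, since the space is divisible.

The complex $\mathbf D(\Theta V)$ has graded pieces $R\Gamma(\bP,\cH_j(\Theta V))$, on which $\nu=x_j$, and the piece $j=1$ is a quotient. For $j>1$, the element $x_j-x_1$ divides a non-zero element of $S$ in $R$. By Lemma~\ref{lem:elem}~(3) it is surjective on $H^{n-1}(\bP,\cH_j(\Theta V))$. Hence
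\[
H^{n-1}(\bP,\cH_1(\Theta V))=\Coker\big(\nu-x_1\text{ on }(\Theta V')^n\big)=\Psi'(\cL).
\]
Applying $T$, we get $T\omega(\Theta V)\cong T\Psi'({}^c\cL)$, compatibly with the central $S$-actions. Both modules are $T$-presented, by Lemma~\ref{lem:pres}. So $\omega(\Theta V)\cong\Psi'({}^c\cL)$, with the functorial action of $\cR$ given by its action on $\cL$.

\textbf{Step 2.} For any finitely generated $N$, Step 1 gives a natural map
\[
\theta_N:\Psi'(\widetilde\Omega N)=N\otimes_\cR\omega(\Theta V)\longrightarrow H^{n-1}\big(\bP,\cH_1(\Psi N)^\flat\big).
\]
The object $V_w$ is the cokernel of the operators $x_{w(i)}-h_i$ on $\Theta V$, and the kernel and image in this presentation are elementary. By Lemma~\ref{lem:elem}~(2) and right exactness, $\theta_{\cA_w}$ is bijective. Moreover $\omega^{i}(\Theta_{s_1}\cdots\Theta_{s_k}V_w)=0$ for $i<n-1$ and all $s_1,\dots,s_k$. This is Lemma~\ref{lem:pres} for $w=1$, and follows by induction on $w$ from Lemma~\ref{lem:soergel}~(1).

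Now let $N$ be good. By Props. \ref{prop:exact} and \ref{prop:nec}~(2), $\Psi(N)$ is a successive extension of the $V_w$. So $\cH_1^{>0}(\Psi N)=0$, $\omega^i(\Psi N)=0$ for $i<n-1$, and $\omega\Psi$ is exact on the filtration of $N$. The source of $\theta$ is right exact, so $\theta_N$ is bijective.

\textbf{Step 3.} It remains to show that $\Psi'(\widetilde\Omega N)\to\Psi'(\Omega N)$ is bijective for good $N$. Both sides are $T$-presented, so we may apply $T$ and consider
\[
\pi_N:\widetilde\Omega N\otimes_\cA TV'\longrightarrow\Omega N\otimes_\cA TV'.
\]
The cokernel of $\widetilde\Omega N\to\Omega N$ is killed by a power of $\prod h_\alpha$, and $TV'$ is divisible. So $\pi_N$ is surjective. It is bijective for $N=\cR$, as $\cL$ is free over $\cA$. If $N$ is a step of the Bruhat filtration of $\cR$, the source of $\pi_N$ embeds in that of $\pi_\cR$, by Step 2. So $\pi_N$ is bijective for these steps, and hence for their quotients $\cA_w$. By Prop.~\ref{prop:good}, the target of $\pi$ is exact on the filtration of a good module. So $\pi_N$ is bijective for all good $N$. All the maps are natural, so (1) passes to direct summands.

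(2) Since $\tau\notin J$, we have $\cH(X\otimes\sF)=\cH(X)\otimes\sF$ at $\tau$ for every representation $\sF$ of $\fg$, compatibly with $Z(\fg)$. So $R\Gamma(\bP,\cH(-))$ commutes with $\Theta$ and the $\Theta_s$. It sends $V$ to $\rho_\wp\otimes_\bT V'[1-n]\cong V'^{\,n}[1-n]$. We conclude as in Step 2, using Lemma~\ref{lem:elem}~(1).
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Let $\fp\subset\bT[1/p]$ be the ideal of $z$, and $\sK$ the Koszul complex on a finite set of generators of $\fp$. We first record a fact on an admissible locally analytic representation $X$ with an action of $\bT$:
\begin{equation}\label{eq:AR}
\text{if $X[\fp]=0$, the same holds for all subquotients of $X^r$, and $\sK\otimes X$ is acyclic.}
\end{equation}
Indeed, each Banach piece $M$ of the dual of $X$ is a noetherian module, on which $\bT$ acts centrally, and $M=\fp M$. By the Artin--Rees lemma, every subquotient $M'$ of $M^r$ satisfies $M'=\fp M'$. The Koszul homology is such a subquotient and is killed by $\fp$.

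Call a bounded complex $N^\bullet$ of direct summands of good modules \emph{negligible} if $\sK\otimes\Psi(N^\bullet)$ is acyclic. If $N^\bullet$ is negligible, so is $B_sN^\bullet$, by \eqref{eq:psi}.

We claim that $\Omega_\sigma N^\bullet$ is also negligible. Apply $R\Gamma(\bP,\cH_1(-)^\flat)$ at $\sigma$ to the acyclic complex $\sK\otimes\Psi(N^\bullet)$. By Prop.~\ref{prop:omega}~(1), $\sK\otimes\Psi'(\Omega_\sigma N^\bullet)$ is acyclic. By Prop.~\ref{prop:good}, the terms of $\Omega_\sigma N^\bullet$ are again summands of good modules. So by Prop.~\ref{prop:omega}~(2), the complex $\sK\otimes\Psi(\Omega_\sigma N^\bullet)$ satisfies the hypotheses of Prop.~\ref{prop:detect} at $\tau$. This is where we use that the Sen weights at $\tau$ are distinct. The claim follows.

Suppose now that $z$ is not $J$-classical of weight $\lambda$. By \eqref{eq:AR}, $\sK\otimes V^{\mathrm{fin}}$ is acyclic. So the complex $C^\bullet\otimes_S\cA$ of Lemma~\ref{lem:soergel}~(3) is negligible. By Prop.~\ref{prop:kato}, there is then a negligible complex $N^\bullet$ whose fibre at $\nu=0$ is not acyclic. Applying $T$, we see that
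\begin{equation}\label{eq:last}
N^\bullet\otimes_\cA(\sK\otimes TV)\quad\text{is acyclic.}
\end{equation}

The complex $\sK\otimes TV$ is not acyclic. Otherwise $(\Theta V^\circ)[\fp]=0$, since $f(z)\neq0$. As $\Theta V^\circ\to V^\circ$ is surjective, \eqref{eq:AR} would give $V^\circ[\fp]=0$. But $V^\circ[\fp]=\widehat\Pi(\rho_z)^{\an}\neq0$.

Let $H$ be the top non-zero cohomology group of $\sK\otimes TV$. It is killed by $\fp$. Since $\nu(z)=0$, the ring $\cA$ acts on $H$ through evaluation at $0$. As a complex of graded free $\cA$-modules, $N^\bullet$ is homotopy equivalent to a non-zero complex whose differentials vanish at $0$. If its top term has rank $r>0$, then the top cohomology of the complex in \eqref{eq:last} is $H^r\neq0$. This contradiction proves the theorem.\qed

\appendix
\section{Density of locally algebraic vectors}
Let $\mathbf P$ be a standard parabolic subgroup of $\mathbf H:=\prod_{\sigma\in\Sigma}\GL_n$, with Levi subgroup $\mathbf M$. Fix a dominant weight $\mu_0$, and let $\Xi$ be the set of irreducible representations of $\mathbf H$ with highest weight in $\mu_0+X^*(\mathbf M)$. Let $I\subset U$ be their common annihilator. In Prop.~\ref{prop:nec}~(1), $\mathbf M$ is the product of $\prod_{\sigma\in J}\GL_n$ and a torus. In Prop.~\ref{prop:nec}~(2), it is the product of one $\GL_2$ and a torus. The factors in which $\mathbf M$ is a torus contribute nothing to $I$, since their algebraic representations are jointly faithful.

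\begin{lemma}\label{lem:dense}
(1) For any field $\kappa\supseteq E$ and any $\mu\in\mu_0+X^*(\mathbf M)\otimes\kappa$, the ideal $I$ kills a non-zero module with the infinitesimal character of highest weight $\mu$.

(2) For a compact open subgroup $K\subset G$, the functions which are locally matrix coefficients of members of $\Xi$ span a dense subspace of $\cC^{\an}(K,E)[I]$.
\end{lemma}
\begin{proof}
We use completed sheaves of differential operators as in \cite{AW}. The members of $\Xi$ are the spaces of sections of the twists of one homogeneous bundle $\mathcal V$ on $\mathbf H/\mathbf P^-$. Let $\cD$ be the sheaf of differential operators on the universal twist of $\mathcal V$. On the big cell $Y$, it is a matrix algebra over the polynomial differential operators, with central variables $\xi_i$ for the twist. Put $U_r:=U(p^r\Lie\mathbf H_{\co_E})$. Let $\cD_r\subset\cD$ be the integral form in which the derivations and the $\xi_i$ are scaled by $p^r$.

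A member of $\Xi$ contains all polynomial sections on $Y$ of degree at most $d$, once its twist is sufficiently dominant. Such twists are Zariski dense in any polydisc around $0$. Hence an element of the $p$-adic completion of $\cD_r(Y)$ which kills all members of $\Xi$ is zero. In particular $I$ is the kernel of $U\to\cD(Y)$. So $I$ kills the polynomial sections on $Y$ of any twist, which proves (1).

The graded sheaf of $\cD_r$ is coherent over $\co\otimes\mathrm{gr}\,U_r$, and $\mathbf H/\mathbf P^-$ is proper. So $\Gamma(\cD_r)$ is finitely generated over $U_r$. Also $\cD_r(Y)/\Gamma(\cD_r)$ has no $p$-torsion. Thus the cokernel of $U_r\to\cD_r(Y)$ has bounded $p$-torsion, and $U_r/(I\cap U_r)\to\cD_r(Y)$ stays injective after completion. So the common annihilator of $\Xi$ in $\widehat{U_r}[1/p]$ is generated by $I$.

Let $\delta$ be a distribution killing the functions in (2), and let $\phi\in\cC^{\an}(K,E)[I]$. Choose $r$ such that $\phi$ is analytic on the cosets of $\mathbb G_r$. On functions analytic on the cosets of $\mathbb G_{r+2}$, we can write $\delta=\sum_g\delta_gu_g$, with $g$ running over coset representatives and $u_g\in\widehat{U_r}[1/p]$. Each $u_g$ kills $\Xi$, so it lies in the ideal generated by $I$. Hence $\delta(\phi)=0$, and (2) follows from the Hahn--Banach theorem.
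\end{proof}

\end{document}
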